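\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\conv}{\operatorname{conv}}

\title{Reweighting Martingales, Smoothed Cuts,\\ and Dimension Reduction in $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $k \ge (\log n)^{C}$, every $n$-point subset of $L_1$ embeds into $\ell_1^k$ with distortion
\[
O\Big(\sqrt{\log n}\,\big(\tfrac{\log\log k}{\log k}\big)^{1/4} + (\log n\log\log n)^{1/3}\Big).
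\]
In particular, for fixed $0<\alpha\le 2/3$, dimension $\exp((\log n)^{\alpha})$ allows distortion $(\log n)^{1/2-\alpha/4+o(1)}$. The best published bound in dimension $n^{o(1)}$ was $O(\sqrt{\log n})$, obtained by passing through Euclidean space. Our result shows that the dimension lower bound of Brinkman and Charikar is tight up to a quasi-polynomial for distortions between $(\log n)^{1/3+o(1)}$ and $(\log n)^{1/2-o(1)}$.
\end{abstract}

\section{Introduction}

A sparsifier replaces a long sum by a short one that takes nearly the same values. Jambulapati, Liu and Sidford \cite{JLS23} and Lee \cite{Lee23} did this for the energy of an $n$-vertex hypergraph using nearly linearly many terms, and later work did the same for arbitrary sums of norms \cite{JLLS23}. These results keep some of the given terms and reweight them, a method that cannot go below about $n$ terms. This paper asks what is possible far below that size, when new terms may be created.

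We study this question for sums of cuts. A metric on an $n$-point set embeds isometrically into $L_1$ exactly when the points can be identified with a set $X\subseteq\{0,1\}^m$ so that
\begin{equation}\label{eq:cuts}
d(x,x')=\sum_{i\in[m]} w_i\,|x_i-x_i'|
\end{equation}
for some weights $w_i>0$ \cite{DL97}. Sparsification shortens this sum to $O(n/\eps^2)$ terms with error $1+\eps$ \cite{NR13}. The set $\{0,e_1,\dots,e_{n-1}\}$ shows that reweighting needs $n-1$ terms for any finite error. If we allow terms $|f(x)-f(x')|$ with arbitrary $f:X\to\R$, then approximating \eqref{eq:cuts} by $k$ terms within a factor $D$ means embedding $X$ into $\ell_1^k$ with \emph{distortion} $D$. This is the \emph{dimension reduction problem in $\ell_1$}; see \cite{Naor18} for a survey.

Brinkman and Charikar \cite{BC05} showed that $D=\Omega(\sqrt{\log n/\log k})$ can be necessary. In the other direction, $X$ embeds into $\ell_2$ with distortion $O(\sqrt{\log n})$ \cite{CNR25}, and a random projection then maps it into $\ell_1^{O(\log n)}$. This route cannot profit from more dimensions, because the hypercube already has Euclidean distortion $\Omega(\sqrt{\log n})$. We know of no published bound better than $O(\sqrt{\log n})$ for any $k=n^{o(1)}$. Our main result gains a power of $\log k$.

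\begin{theorem}[Dimension reduction in $\ell_1$]\label{thm:main}
There is an absolute constant $C$ such that for all sufficiently large $n$ and all $k\ge(\log n)^C$, every $n$-point subset of $L_1$ embeds into $\ell_1^k$ with distortion at most
\[
C\sqrt{\log n}\,\Big(\frac{\log\log k}{\log k}\Big)^{1/4}+C(\log n\log\log n)^{1/3}.
\]
\end{theorem}

To compare this with the lower bound, let $k(n,D)$ be the least dimension in which distortion $D$ is always possible, and put $\beta=(\log n)/D^2$. If $\beta\ge2$ and $D$ is at least a large constant times $(\log n\log\log n)^{1/3}$, then \cite{BC05} and Theorem~\ref{thm:main} give
\[
\Omega(\beta)\ \le\ \log k(n,D)\ \le\ O(\beta^2\log\beta+\log\log n).
\]

The proof has two parts. The first is a \emph{reweighting martingale}, which changes the weights in \eqref{eq:cuts} at random, differently in different parts of $X$. It lets us superimpose many Euclidean embeddings while paying for the expansion of only one. The second part samples \emph{smoothed cuts}, and handles the few scales at which the martingale is ineffective.

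\paragraph{Paper Organization.}
Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:random} reduces the problem to constructing one random real function. Section~\ref{sec:regular} divides pairs of points into regular and irregular pairs, and Section~\ref{sec:overview} outlines the argument. Section~\ref{sec:energy} proves the estimates shared by both parts. Section~\ref{sec:cuts} treats irregular pairs. Section~\ref{sec:martingale} treats regular pairs and completes the proof.

\subsection{General Notation}\label{sec:notation}
Logarithms are natural, $L=\log n$, and $n$ is sufficiently large. The letters $C,c$ denote positive absolute constants that may change between occurrences. For positive weights $v\in\R^m$ and $y,y'\in[0,1]^m$, let $d_v(y,y')=\sum_i v_i|y_i-y'_i|$, and write $d=d_w$. We often use that $d_v(y,a)$ is affine in $y\in[0,1]^m$ when $a\in\{0,1\}^m$. When working in a subset $Y\subseteq X$, we write $B(x,r)$ for the closed $d$-ball in $Y$. The norm $\|Z\|_{\psi_1}$ is the infimum of those $b>0$ with $\E e^{|Z|/b}\le2$.

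\subsection{From Embeddings to Random Functions}\label{sec:random}

\begin{definition}
A random function $f:Y\to\R$ is \emph{$(D,\Lambda)$-bounded} if for all $x,x'\in Y$,
\[
\E|f(x)-f(x')|\le D\,d(x,x')\qquad\text{and}\qquad \|f(x)-f(x')\|_{\psi_1}\le \Lambda\, d(x,x').
\]
It \emph{separates} the pair $\{x,x'\}$ if $\E|f(x)-f(x')|\ge d(x,x')$.
\end{definition}

The parameter $\Lambda$ plays the role of the total sampling score in sparsification: it controls how many independent samples are needed.

\begin{lemma}\label{lem:sample}
If a $(D,\Lambda)$-bounded function with $D,\Lambda\ge1$ separates every pair in $Y\subseteq X$, then $Y$ embeds into $\ell_1^k$ with distortion $3D$ for some $k\le C\Lambda^2L$.
\end{lemma}
\begin{proof}
Use $k$ independent copies of $f/k$ as coordinates. By Bernstein's inequality, the image distance of a pair is within $d(x,x')/2$ of its mean except with probability $2e^{-ck/\Lambda^2}$. Take a union bound over pairs.
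\end{proof}

We will add random functions with independent uniform signs. The parameters $D$ and $\Lambda$ then add. Since $\E_\sigma|a+\sigma b|\ge|b|$, the expected increment of the sum on any pair is at least that of each summand.

\subsection{Regular Pairs}\label{sec:regular}

We deduce Theorem~\ref{thm:main} from the following tradeoff.

\begin{theorem}[Two-parameter bound]\label{thm:two}
Let $T,p$ be integers with $2\le T\le L$ and $p\ge5T+22\log L$. Then $X$ embeds into $\ell_1^k$ with $k\le4^{9p}$ and distortion at most
\[
C\Big(\sqrt{L\log T/T}+\sqrt{TL/p}+T\Big).
\]
\end{theorem}

Fix such $T$ and $p$ for the rest of the paper, and set
\[
G=L/T,\qquad \lambda=64L^2,\qquad K=4^TL^6,\qquad M=4^p.
\]
Note that $G\ge1$ and $M\ge K^5$.

\begin{definition}[Regular pairs]
A pair of points $x,x'\in Y$ at distance $\delta>0$ is \emph{regular in $Y$} if
\[
|B(z,2K^4\delta)|\le e^G\,|B(z,\delta/1000)|\qquad\text{for both } z\in\{x,x'\}.
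\]
Otherwise it is \emph{irregular}.
\end{definition}

The balls around a point can grow by a factor $e^G$ at most $T$ times. Hence the irregular pairs caused by a given point have lengths in at most $T$ ranges of scales.

\subsection{Overview of the Martingale}\label{sec:overview}

Split the scales into $T$ blocks, so that balls grow by a factor $e^{O(G)}$ across each block. Euclidean methods handle one block with distortion $O(\sqrt G)$. Adding the resulting functions with random signs costs $\sqrt{TG}=\sqrt L$, which gains nothing.

We start instead from the linear function $y\mapsto\sum_iw_iy_i$ on the solid cube. To it we add a symmetric random function $H$ that handles the top block and typically satisfies $|\partial_iH|\le w_i/2$. The partial derivatives of the sum typically stay positive, and their means are still $w_i$. So the expected increment of the sum on any pair is still at most about its distance, and adding $H$ was almost free.

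On a small cluster the sum is nearly linear, and its coefficients are new weights $v$. These define another $\ell_1$ metric $d_v$. We handle the next block inside the cluster using $d_v$ in place of $d$, and continue. The weights form a martingale, and each step changes them by a bounded factor, so $\Lambda$ is only $2^{O(T)}L^{O(1)}$.

Near-linearity requires a gap of scales between consecutive steps, which regular pairs can afford. For irregular pairs we sample cuts at the appropriate scale. A sampled cut has huge increments on very close pairs, so we smooth it first. The price of smoothing is the square root of the local growth at the smoothing scale, and we average this price over $p$ scales.

\subsection{Related Work}

\paragraph{Sparsifying sums.}
The bound of \cite{NR13} rests on the theorem of Batson, Spielman and Srivastava \cite{BSS12}. Recently Liu and Zhang \cite{LZ26} removed the dependence on rank from the hypergraph bound of \cite{JLS23,Lee23}, and Reis and Rothvoss \cite{RR26} obtained $\ell_1$ sparsifiers of linear size. All of these are reweighting theorems.

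\paragraph{Dimension reduction.}
Lee and Naor \cite{LN04} gave a short proof of the lower bound of \cite{BC05}. Charikar and Sahai \cite{CS02} showed that linear maps can require distortion $\Omega(\sqrt{n/k})$, so the embeddings in Theorem~\ref{thm:main} must be nonlinear.

\paragraph{Sources of the methods.}
Weighting scales by local growth is the measured descent idea of \cite{KLMN05}. Lemma~\ref{lem:step} is a smooth, local form of the Euclidean embedding theorems of \cite{ARV09,CNR25}. We prove it directly because we need its derivative bounds, but its square-root dependence is not new. The Gibbs measure in Section~\ref{sec:energy} is the one from stochastic localization \cite{Eld13}. Combining Gaussian projections with scalar Lipschitz extension goes back to \cite{JL84}.

Rounding fractional cuts by a function that is flat at $0$ and $1$ comes from recent work on Lipschitz extension into $L_1$ \cite{OAI26,Naor26}, and Lemma~\ref{lem:smooth} is a local version of that idea. Parities of sampled cuts appear in \cite{KOR00}. Our contribution is the reweighting martingale and its combination with these tools.

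\paragraph{Future work.}
We do not close the gap between the exponent $1/4$ in Theorem~\ref{thm:main} and the exponent $1/2$ in \cite{BC05}. The loss comes from irregular pairs, whose costs add over the $T$ ranges of scales. Our bound says nothing about distortions below $(\log n)^{1/3}$, and we make no claims about running time.

\section{Noisy Free Energies}\label{sec:energy}

In this section we fix a nonempty set $W\subseteq\{0,1\}^m$ and positive weights $v$. Let $\gamma\in\R^m$ be a standard Gaussian vector and let $\Gamma(a)=\sum_i\sqrt{v_i}\,\gamma_ia_i$. For $a,a'\in\{0,1\}^m$, the variance of $\Gamma(a)-\Gamma(a')$ is $d_v(a,a')$.

\begin{definition}\label{def:energy}
For $t>0$ and $y\in[0,1]^m$, let
\[
A_t(y)=\log\sum_{a\in W}e^{-t\,d_v(y,a)},\qquad
\Phi_t(y)=\log\sum_{a\in W}e^{\sqrt t\,\Gamma(a)-t\,d_v(y,a)}.
\]
The \emph{local growth} is $g_t(y)=A_{t/4}(y)-A_t(y)\ge0$. Let $\pi_y$ be the probability measure on $W$ proportional to the summands in $\Phi_t(y)$, and let $\mu_t(y)=\E_\gamma\E_{a\sim\pi_y}[a]\in[0,1]^m$.
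\end{definition}

We have $\partial_i\Phi_t=tv_i\E_{\pi_y}[2a_i-1]$, and $\partial_i\partial_{i'}\Phi_t$ is $t^2v_iv_{i'}$ times a covariance of two signs. The same formulas with $\gamma=0$ apply to $A_t$. Therefore
\begin{equation}\label{eq:deriv}
|\partial_ih|\le tv_i,\qquad|\partial_i\partial_{i'}h|\le t^2v_iv_{i'}\qquad\text{for }h\in\{A_t,\Phi_t\},
\end{equation}
and for every coordinate $i$,
\begin{equation}\label{eq:mulip}
|\mu_t(y)_i-\mu_t(y')_i|\le \tfrac t2\,d_v(y,y').
\end{equation}

The next lemma says that $\mu_t$ stays near the identity and is Lipschitz into a Hilbert space.

\begin{lemma}\label{lem:mu}
For all $x,x'\in\{0,1\}^m$,
\[
d_v(x,\mu_t(x))\le\frac{4g_t(x)}{t}\qquad\text{and}\qquad\sum_iv_i\big(\mu_t(x)_i-\mu_t(x')_i\big)^2\le t\,d_v(x,x')^2.
\]
\end{lemma}
\begin{proof}
The function
\[
\Psi(s)=\E\log\sum_{a\in W}\exp\big(\sqrt t\,(\Gamma(a)-\Gamma(x))-s\,d_v(x,a)\big)
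\]
is convex, and $-\Psi'(t)=d_v(x,\mu_t(x))$. Convexity in $\gamma$ gives $\Psi(t)\ge A_t(x)$. Moving the expectation inside the logarithm gives $\Psi(3t/4)\le A_{t/4}(x)$. Thus $-\frac t4\Psi'(t)\le\Psi(3t/4)-\Psi(t)\le g_t(x)$, which is the first claim.

For the second, let $V=\Phi_t(x)-\Phi_t(x')$. Gaussian integration by parts gives $\E[\gamma_iV]=\sqrt{tv_i}\,(\mu_t(x)_i-\mu_t(x')_i)$. By Bessel's inequality and \eqref{eq:deriv}, the squares of these numbers sum to at most $\E V^2\le t^2d_v(x,x')^2$.
\end{proof}

We say that $t$ \emph{resolves} distinct points $x,x'\in\{0,1\}^m$ if $g_t(x)$ and $g_t(x')$ are both at most $t\,d_v(x,x')/16$. In that case $\Phi_t$ distinguishes the two points, even when it is read as an angle.

\begin{lemma}\label{lem:resolve}
Suppose that $t$ resolves $x,x'$, and let $\delta=d_v(x,x')$. Then $t\delta\ge1$, and for every $0<s\le t\delta$,
\[
\E\sin^2\Big(\frac{\Phi_t(x)-\Phi_t(x')}{2\sqrt s}\Big)\ge\frac1{25}.
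\]
\end{lemma}
\begin{proof}
Let $u(y)=\sum_iv_i(x_i-x'_i)y_i$. This function is $1$-Lipschitz for $d_v$, its range on the cube has length $\delta$, and $u(x)-u(x')=\delta$. By Lemma~\ref{lem:mu},
\begin{equation}\label{eq:gap}
u(\mu_t(x))-u(\mu_t(x'))\ge\delta/2.
\end{equation}
The left side is at most $t\delta^2/2$ by \eqref{eq:mulip}, so $t\delta\ge1$.

Put $V=(\Phi_t(x)-\Phi_t(x'))/\sqrt s$ and $\nu=\sqrt{t\delta/s}\ge1$. Let $V'$ be the derivative of $V$ in $\gamma$ along the unit vector $e$ with $e_i=\sqrt{v_i/\delta}\,(x_i-x'_i)$. Then
\[
V'=\frac{\nu}{\delta}\big(\E_{\pi_x}u-\E_{\pi_{x'}}u\big).
\]
Hence $|V'|\le\nu$, and $\E V'\ge\nu/2$ by \eqref{eq:gap}. Write $\eta=\E\sin^2(V/2)$. Using $\cos V=1-2\sin^2(V/2)$, integration by parts and Cauchy--Schwarz,
\[
\nu\big(\tfrac12-2\eta\big)\le\E[V'\cos V]=\E[\langle\gamma,e\rangle\sin V]\le2\sqrt\eta .
\]
This is impossible if $\eta<1/25$.
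\end{proof}

We turn angles into real numbers with a uniform random phase $\theta\in[0,2\pi]$. For $b,b'\ge0$,
\begin{equation}\label{eq:phase}
\E_\theta\big|b\cos(\alpha+\theta)-b'\cos(\alpha'+\theta)\big|
=\frac2\pi\sqrt{(b-b')^2+4bb'\sin^2\tfrac{\alpha-\alpha'}2}
\ \ge\ \frac b2\sin^2\frac{\alpha-\alpha'}2 .
\end{equation}

\section{Irregular Pairs from Smoothed Cuts}\label{sec:cuts}

In this section we prove the following theorem.

\begin{theorem}\label{thm:irregular}
Every $Y\subseteq X$ has a $\big(C(T+\sqrt{TL/p}),\,CTM^4\big)$-bounded random function that separates all pairs that are irregular in $Y$.
\end{theorem}

We use Definition~\ref{def:energy} with $W=Y$ and $v=w$. For $x\in Y$ we have $0\le A_t(x)\le L$, so telescoping gives
\begin{equation}\label{eq:total}
\sum_{t\in4^{\Z}}g_t(x)\le L.
\end{equation}
Let $\varphi(z)=3z^2-2z^3$. It maps $[0,1]$ to itself, fixes $0$ and $1$, and is $\frac32$-Lipschitz there. The \emph{smoothed $i$-th cut} is $S_{t,i}(x)=\varphi(\mu_t(x)_i)$. We first bound the cost of smoothing.

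\begin{lemma}\label{lem:smooth}
Let $x,x'\in Y$, $\delta=d(x,x')$ and $g=g_t(x)+g_t(x')$. Then
\[
\sum_iw_i\,|S_{t,i}(x)-S_{t,i}(x')|\le C(1+\sqrt g)\,\delta .
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:mu} and the triangle inequality, the sum is at most $\frac32(\delta+4g/t)$. This suffices if $t\delta\ge\sqrt g$.

Suppose that $t\delta<\sqrt g$. Let $a_i=|\mu_t(x)_i-x_i|$ and $b_i=|\mu_t(x)_i-\mu_t(x')_i|$. Since $\varphi'(z)=6z(1-z)\le6|z-x_i|$, the sum is at most $6\sum_iw_i(a_i+b_i)b_i$. Lemma~\ref{lem:mu} gives $\sum_iw_ia_i^2\le\sum_iw_ia_i\le4g/t$ and $\sum_iw_ib_i^2\le t\delta^2$. By Cauchy--Schwarz the sum is at most $12\sqrt g\,\delta+6t\delta^2\le18\sqrt g\,\delta$.
\end{proof}

Next we build cutoffs that locate the irregular scales. Let $I$ be the set of pairs $(j,r)$ with $j\in\Z$ and $r$ a power of two in $[M^{j-1}/4,M^j]$.

\begin{lemma}\label{lem:cutoff}
There are $1$-Lipschitz functions $\kappa_{j,r}:Y\to[0,r]$, for $(j,r)\in I$, with the following properties.
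\begin{enumerate}
\item At each point at most $4T$ of them are nonzero, and at most two for each $j$.
\item Each irregular pair at distance $\delta$ has an endpoint $z$ and an index $(j,r)$ such that
\[
\kappa_{j,r}(z)\ge r/4\qquad\text{and}\qquad M^{j-2}\le\delta\le2500\,r.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For integers $\ell\ge1$ with $e^{\ell G}\le|Y|$, let $\rho_\ell(x)$ be the least $r$ with $|B(x,r)|\ge e^{\ell G}$. There are at most $T$ such functions, and each is $1$-Lipschitz. If there are none, then all pairs are regular and we take $\kappa_{j,r}=0$. Otherwise define the $1$-Lipschitz functions
\[
R_j=\max_\ell\min\{\rho_\ell,\,2M^j-\rho_\ell\}\le M^j,\qquad\kappa_{j,r}=\big(r-|R_j-2r|\big)_+ .
\]
If $\kappa_{j,r}(x)>0$ then $r<R_j(x)<3r$, which allows at most two values of $r$ for each $j$. It also forces $M^{j-1}/4<\rho_\ell(x)<2M^j$ for some $\ell$, which allows at most two values of $j$ for each $\ell$. This proves the first property.

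An irregular pair has an endpoint $z$ and an index $\ell$ with $\delta/1000<\rho_\ell(z)\le2K^4\delta$. Choose $j$ with $M^{j-1}<\rho_\ell(z)\le M^j$. Then $R_j(z)\ge\rho_\ell(z)$ and $\delta\ge M^{j-2}$. The power of two with $\frac54r\le R_j(z)<\frac52r$ satisfies the second property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irregular}]
For each $(j,r)\in I$, choose $t$ uniformly from the $p$ powers of four in $[M^{3-j},M^{4-j})$. Choose independent Poisson variables $N_i$ with means $w_i/r$, and a uniform phase $\theta$. Set
\[
f_{j,r}(x)=\kappa_{j,r}(x)\cos\Big(\theta+\pi\sum_iN_iS_{t,i}(x)\Big).
\]
Only finitely many of these functions are nonzero. Let $f$ be their sum with independent random signs. Fix a pair $x,x'$ at distance $\delta$, and write $\Delta_i=S_{t,i}(x)-S_{t,i}(x')$.

\emph{Upper bounds.} We have $|f_{j,r}(x)-f_{j,r}(x')|\le\delta+Z$, where $Z=\pi r\sum_iN_i|\Delta_i|$. Let $\bar g_j$ be the sum of $g_t(x)+g_t(x')$ over the $p$ possible values of $t$. By Lemma~\ref{lem:smooth} and Jensen's inequality,
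\[
\E|f_{j,r}(x)-f_{j,r}(x')|\le C\big(1+\sqrt{\bar g_j/p}\big)\delta .
\]
At most $8T$ indices contribute, and at most four of them share a value of $j$. The ranges of $t$ for different $j$ are disjoint, so $\sum_j\bar g_j\le2L$ by \eqref{eq:total}. Cauchy--Schwarz now gives $\E|f(x)-f(x')|\le C(T+\sqrt{TL/p})\delta$.

Given $t$, the variable $Z$ is compound Poisson. Its jumps are at most $b=3M^4\delta$, by \eqref{eq:mulip} and $rt\le M^4$. Its mean is at most $C\sqrt L\,\delta\le b$. Hence $\E e^{Z/(3b)}\le\exp(e^{1/3}-1)<2$, and $\|f(x)-f(x')\|_{\psi_1}\le CTM^4\delta$.

\emph{Lower bound.} Suppose that the pair is irregular, and take $(j,r)$ from Lemma~\ref{lem:cutoff}. For both endpoints $z$, Lemma~\ref{lem:mu} gives $d(z,\mu_t(z))\le4LM^{j-3}\le\delta/100$. Thus $\sum_iw_i|\Delta_i-(x_i-x_i')|\le0.03\,\delta$. It follows that the coordinates with $\frac12\le|\Delta_i|\le1$ have total weight at least $\delta/2$. For $V=\pi\sum_iN_i\Delta_i$ and any fixed $t$, the Poisson characteristic function gives
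\[
\E\cos V\le\exp\Big(-\sum_i\frac{w_i}r\big(1-\cos(\pi\Delta_i)\big)\Big)\le e^{-\delta/(2r)} .
\]
Since $\delta\le2500r$, we get $\E\sin^2(V/2)\ge c\delta/r$. By \eqref{eq:phase}, $\E|f_{j,r}(x)-f_{j,r}(x')|\ge c\delta$. So a constant multiple of $f$ separates every irregular pair.
\end{proof}

\section{Regular Pairs from a Reweighting Martingale}\label{sec:martingale}

We call $Y\subseteq X$ \emph{hierarchical} if for every $j\in\Z$ it has a partition $\cP_j$ whose parts have diameter at most $K^j$ and mutual distance greater than $K^j/\lambda$. Since $K\ge\lambda$, the partition $\cP_j$ refines $\cP_{j+1}$. We write $\cP_j(x)$ for the part containing $x$. The main result of this section is the following.

\begin{theorem}\label{thm:regular}
Every hierarchical $Y\subseteq X$ has a $(C\sqrt{G\log T},\,K)$-bounded random function that separates all pairs that are regular in $Y$.
\end{theorem}

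\subsection{Reduction to Hierarchical Sets}

We use two published results about finite metric spaces.
\begin{itemize}
\item \emph{Padded partitions} \cite[Lemma 3.1]{MN07}. For each $\Delta>0$ there is a random partition $\cP$ into sets of diameter at most $\Delta$ such that, for all $x$ and $0<r\le\Delta/8$,
\[
\Pr[B(x,r)\subseteq\cP(x)]\ge\big(|B(x,\Delta/8)|/|B(x,\Delta)|\big)^{16r/\Delta}.
\]
\item \emph{Lipschitz extension} \cite{JLS86}. A map from a subset with at most $n$ points into a Banach space extends to the whole metric space, with its Lipschitz constant multiplied by at most $C\log n$.
\end{itemize}

\begin{lemma}\label{lem:reduce}
If every hierarchical subset of $X$ embeds into $\ell_1^k$ with distortion $D$, then $X$ embeds into $\ell_1^{Nk}$ with distortion $CD$, where $N=\lceil3L^2\rceil$.
\end{lemma}
\begin{proof}
Draw a padded partition of $X$ for each $\Delta=K^j$. Let $Y$ consist of the points $x$ such that, for every $j$, the ball of radius $K^j/\lambda$ in $X$ around $x$ lies in one part. Then $Y$ is hierarchical. With balls taken in $X$,
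\[
\Pr[x\notin Y]\le\frac{16}\lambda\sum_j\log\frac{|B(x,K^j)|}{|B(x,K^{j-1})|}\le\frac1{4L}.
\]
Take $N$ independent copies of $Y$. A given point is missing from more than $N/L$ of them with probability at most $(e/4)^{N/L}<1/n$. Fix copies for which this happens to no point.

Embed each copy by a noncontracting $D$-Lipschitz map, and extend the map to $X$ with Lipschitz constant $CLD$. Concatenate these maps and divide by $N$. Each pair lies in all but $2N/L$ of the copies, so its distance is multiplied by a factor between $1-2/L$ and $D+2CD$.
\end{proof}

\subsection{Constructing One Step}

The next lemma supplies the perturbation for one block of scales. Property (b) keeps the weights positive up to a small error, (c) gives near-linearity on small clusters, and (d) gives separation.

\begin{lemma}\label{lem:step}
Let $W\subseteq\{0,1\}^m$ be nonempty with $|W|\le e^{\ell G}$, let $v$ be positive weights, and let $t_0>0$. Define $A_t$ using $W$ and $v$. There is a random smooth function $H:[0,1]^m\to\R$, with the same law as $-H$, such that $H$ and $\xi_i=\partial_iH/v_i$ satisfy the following at every $y\in[0,1]^m$.
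\begin{enumerate}
\item[(a)] $|H(y)|\le C\sqrt G/t_0$ and $|\xi_i(y)|\le C\sqrt G$.
\item[(b)] $\E\big(|\xi_i(y)|-\frac12\big)_+\le1/T$.
\item[(c)] If $\tau>0$ and $A_{\tau/4}(y)\le(\ell-4)G$, then $|\partial_{i'}\xi_i(y)|\le C\sqrt G\,\tau v_{i'}$.
\end{enumerate}
In addition:
\begin{enumerate}
\item[(d)] Let $x,x'\in W$ with $0<\delta=d_v(x,x')\le1/t_0$. Suppose that $A_t(z)\ge(\ell-2)G-t\delta/100$ for all $t>0$ and both $z\in\{x,x'\}$. Then $\E|H(x)-H(x')|\ge c\delta/\sqrt{G\log T}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $|W|=1$, take $H=0$. Otherwise let $\delta_{\min}$ be the least $d_v$-distance between distinct points of $W$. Let $t$ range over the powers of four in $[t_0,160G/\delta_{\min}]$, and $s$ over the powers of two in $[2^{-7},8G]$. Fix a smooth function $\chi:\R\to[0,1]$ that is $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$. With a uniform phase $\theta$ and independent uniform signs $\sigma_{t,s}$, define
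\[
F_{t,s}=\frac st\;\chi\Big(\frac{g_{t/4}}s\Big)\,\chi\Big(\frac{A_{t/4}}G-\ell+4\Big)\cos\Big(\theta+\frac{\Phi_t}{\sqrt s}\Big),
\qquad
H=\frac{\eps}{\sqrt G}\sum_{t,s}\sigma_{t,s}F_{t,s}.
\]
Here $\eps=c_0/\sqrt{\log T}$ for a small absolute constant $c_0$.

\emph{Derivative bounds.} By \eqref{eq:deriv} and $2^{-7}\le s\le8G$, each of the three factors following $s/t$ has first derivatives at most $Ctv_i/\sqrt s$ and second derivatives at most $Ct^2v_iv_{i'}/\sqrt s$. Hence
\begin{equation}\label{eq:F}
|F_{t,s}|\le s/t,\qquad|\partial_iF_{t,s}|\le C\sqrt s\,v_i,\qquad|\partial_i\partial_{i'}F_{t,s}|\le C\sqrt s\,t\,v_iv_{i'} .
\end{equation}
Call $(t,s)$ \emph{active} at $y$ if $g_{t/4}(y)\ge s/2$ and $A_{t/4}(y)>(\ell-4)G$. If it is not active, then $F_{t,s}$ vanishes near $y$. Activity does not depend on the random choices. For fixed $t$, the active values of $s$ sum to at most $4g_{t/4}(y)$. Over the values of $t$ with $A_{t/4}(y)>(\ell-4)G$, the sum of $g_{t/4}(y)=A_{t/16}(y)-A_{t/4}(y)$ telescopes to at most $4G$, because $A_{t/16}\le\log|W|\le\ell G$. Therefore
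\begin{equation}\label{eq:active}
\sum_{(t,s)\text{ active}}s\le16G,\qquad\sum_{(t,s)\text{ active}}\sqrt s\le CG,
\end{equation}
where the second bound uses $s\ge2^{-7}$.

Property (a) follows from \eqref{eq:F} and \eqref{eq:active}. So does (c), since its hypothesis forces every active $t$ to be less than $\tau$. Given $\gamma$ and $\theta$, the variable $\xi_i(y)$ is a sum of independent signs with total variance at most $C\eps^2$. Hoeffding's inequality gives $\Pr[|\xi_i(y)|>u]\le2e^{-u^2/(C\eps^2)}$. Integrating over $u\ge\frac12$ proves (b) when $c_0$ is small.

\emph{Separation.} Under the hypothesis of (d), $g_t(z)\le2G+t\delta/100$ at both endpoints. So every $t\ge40G/\delta$ resolves $x,x'$. Let $t$ be the smallest power of four that resolves them. By Lemma~\ref{lem:resolve} it exists and satisfies $1\le t\delta\le160G$, so it lies in our range.

Since $t/4$ does not resolve the pair, one endpoint, say $x$, has $g_{t/4}(x)>t\delta/64$. Choose the power of two $s\in(t\delta/128,\,t\delta/64]$, which also lies in our range. Moreover,
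\[
A_{t/4}(x)\ge(\ell-2)G-t\delta/400\ge(\ell-3)G.
\]
Thus both cutoffs in $F_{t,s}$ equal $1$ at $x$. By \eqref{eq:phase} and Lemma~\ref{lem:resolve},
\[
\E|F_{t,s}(x)-F_{t,s}(x')|\ge\frac{s}{50\,t}\ge c\delta .
\]
Averaging over the sign $\sigma_{t,s}$ gives (d).
\end{proof}

\subsection{Constructing the Martingale}

Let $Y$ be hierarchical, and fix an integer $J$ with $K^J\ge K^4\operatorname{diam}(Y)$. For $\ell\in\{1,\dots,T+4\}$, define
\[
j_\ell(x)=\max\{j\le J:\ |\cP_j(x)|\le e^{\ell G}\},\qquad W_\ell(x)=\cP_{j_\ell(x)-1}(x).
\]
The function $j_\ell$ is constant on $\cP_{j_\ell(x)}(x)$. So the sets $W_\ell(x)$ partition $Y$, and we call them the \emph{$\ell$-clusters}. These partitions get coarser as $\ell$ increases. For $\ell\ge T$ the only $\ell$-cluster is $Y$.

Fix a residue class modulo $5$, and list its members in $\{1,\dots,T+4\}$ as $\ell_1>\ell_2>\cdots$. There are at most $T$ of them, and $\ell_1\ge T$. Give the unique $\ell_1$-cluster the weights $w$. Let $\clip$ be the nearest-point map from $\R$ to $[-\frac12,\frac12]$. For $q=1,2,\dots$, process each $\ell_q$-cluster $W$, with weights $v$, as follows.
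\begin{enumerate}
\item Using fresh randomness, draw $H$ from Lemma~\ref{lem:step} with $\ell=\ell_q$ and $t_0=K^{2-j_{\ell_q}(x)}$, where $x\in W$.
\item For each $\ell_{q+1}$-cluster $W'\subseteq W$, take a point $z\in W'$ fixed in advance, and give $W'$ the weights
\[
v'_i=v_i\big(1+\clip\xi_i(z)\big).
\]
\end{enumerate}
Write $v^{q,x}$, $H^{q,x}$ and $\xi^{q,x}$ for the objects attached to $W_{\ell_q}(x)$ in round $q$. Since $\clip$ is odd and each $H$ is symmetric, the weights form a martingale in $q$. In particular,
\begin{equation}\label{eq:weights}
\E v_i^{q,x}=w_i\qquad\text{and}\qquad2^{-T}w_i\le v_i^{q,x}\le2^Tw_i .
\end{equation}
Our random function is
\begin{equation}\label{eq:f}
f(x)=\sum_iw_ix_i+\sum_qH^{q,x}(x).
\end{equation}

We first show that the jumps between clusters are negligible, and that each step is nearly linear on the clusters of the next round.

\begin{lemma}\label{lem:errors}
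The following hold for every outcome of the construction.
\begin{enumerate}
\item If $x'\in Y\setminus W_{\ell_q}(x)$, then $|H^{q,x}(x)|\le d(x,x')/T$.
\item If $y,z\in\conv W_{\ell_{q+1}}(x)$, then $|\xi_i^{q,x}(y)-\xi_i^{q,x}(z)|\le1/T$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first claim let $j=j_{\ell_q}(x)$. Then $d(x,x')>K^{j-1}/\lambda$, while $|H^{q,x}|\le C\sqrt G\,K^{j-2}$ by Lemma~\ref{lem:step}(a). The ratio is at most $C\sqrt G\lambda/K\le1/T$.

For the second claim let $j=j_{\ell_{q+1}}(x)$ and $U=\conv\cP_{j-1}(x)$. If $y\in U$ and $a\in Y\setminus\cP_j(x)$, then $d(y,a)>K^j/\lambda$, because $d(\cdot,a)$ is affine. Put $\tau=2^{T+2}\lambda LK^{-j}$, and compute $A_{\tau/4}(y)$ with the cluster and weights of round $q$. By \eqref{eq:weights}, each point outside $\cP_j(x)$ contributes at most $1/n$ to the sum. Hence
\[
A_{\tau/4}(y)\le\log\big(e^{(\ell_q-5)G}+1\big)\le(\ell_q-4)G\qquad\text{for all }y\in U.
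\]
In the weights of round $q$, the set $U$ has diameter at most $2^TK^{j-1}$. By Lemma~\ref{lem:step}(c), the function $\xi^{q,x}_i$ varies on $U$ by at most $C\sqrt G\,4^T\lambda L/K\le1/T$.
\end{proof}

The next lemma is the point of the construction: the expected expansion does not grow with the number of rounds.

\begin{lemma}\label{lem:upper}
The function $f$ in \eqref{eq:f} is $(5,\,CT2^T\sqrt G)$-bounded.
\end{lemma}
\begin{proof}
Fix $x,x'$ at distance $\delta$. They share a cluster in rounds $1,\dots,Q$ for some $Q\ge1$, and in no later round. By Lemma~\ref{lem:errors}, the later rounds contribute at most $2\delta$ to $|f(x)-f(x')|$. Dropping the superscript $x$, what remains is $h(x)-h(x')$, where
\[
h(y)=\sum_iw_iy_i+\sum_{q\le Q}H^q(y).
\]
Fix $y$ on the segment from $x$ to $x'$, and let $\hat v_i^{q+1}=v_i^q(1+\clip\xi_i^q(y))$. This is the weight we would obtain by updating at $y$. Since $v^1=w$, telescoping gives
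\[
\partial_ih(y)=w_i+\sum_{q\le Q}v_i^q\xi_i^q(y)
=\hat v_i^{Q+1}+\sum_{q\le Q}v_i^q\big(\xi_i^q(y)-\clip\xi_i^q(y)\big)+\sum_{q<Q}\big(\hat v_i^{q+1}-v_i^{q+1}\big).
\]
The first term on the right is positive and has mean $w_i$. Each term of the first sum has expected absolute value at most $w_i/T$, by Lemma~\ref{lem:step}(b) and \eqref{eq:weights}. Each term of the second sum has absolute value at most $v_i^q/T$, by Lemma~\ref{lem:errors}. Thus $\E|\partial_ih(y)|\le3w_i$. Integrating along the segment gives $\E|h(x)-h(x')|\le3\delta$.

Finally, Lemma~\ref{lem:step}(a) and \eqref{eq:weights} give $|\partial_ih|\le CT2^T\sqrt G\,w_i$ for every outcome. This bounds the $\psi_1$ norm.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $x,x'$ be a regular pair at distance $\delta$. For one of the five residue classes, the function $f$ satisfies $\E|f(x)-f(x')|\ge c\delta/\sqrt{G\log T}$.
\end{lemma}
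\begin{proof}
Let $\ell=\lceil G^{-1}\log|B(x,K^4\delta)|\rceil\in\{1,\dots,T\}$. Take the residue class of $\ell$, and let $\ell=\ell_q$. For $z\in\{x,x'\}$ put $B_z=B(z,\delta/1000)$. Since $B(x,K^4\delta)\subseteq B(z,2K^4\delta)$, regularity gives $|B_z|\ge e^{(\ell-2)G}$.

If $K^j\le K^4\delta$, then $j\le J$ and $|\cP_j(x)|\le e^{\ell G}$. Hence $K^{j_\ell(x)}>K^3\delta$. It follows that $W=W_\ell(x)$ contains $B(x,2\delta)$, and therefore contains $B_x$ and $B_{x'}$. It also follows that the parameter $t_0$ of this cluster is less than $1/(K\delta)$. Let $v$ and $H$ be its weights and its function. Then $d_v(x,x')\le2^T\delta\le1/t_0$.

Let $b_z$ be the average of $d_v(z,a)$ over $a\in B_z$. By Jensen's inequality, $A_t(z)\ge(\ell-2)G-tb_z$ for all $t>0$. So Lemma~\ref{lem:step}(d) applies whenever $d_v(x,x')\ge100(b_x+b_{x'})$, and in all cases
\[
\E\big[\,|H(x)-H(x')|\ \big|\ v\big]\ge\frac{c}{\sqrt{G\log T}}\big(d_v(x,x')-100b_x-100b_{x'}\big).
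\]
The expression in parentheses is linear in $v$. By \eqref{eq:weights}, its mean is at least $0.8\,\delta$.

The rounds after $q$ have mean zero given the first $q$ rounds, so deleting them cannot increase $\E|f(x)-f(x')|$. Given the rounds before $q$, the increment $H(x)-H(x')$ is symmetric. Therefore $\E|f(x)-f(x')|\ge\E|H(x)-H(x')|$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Add the functions \eqref{eq:f} for the five residue classes with independent signs, and multiply by $C\sqrt{G\log T}$. Apply Lemmas~\ref{lem:upper} and~\ref{lem:lower}, and note that $CT2^TG\sqrt{\log T}\le K$.
\end{proof}

It remains to combine the two parts and choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $Y\subseteq X$ be hierarchical. Add the functions of Theorems~\ref{thm:irregular} and~\ref{thm:regular} with independent signs. The sum separates every pair in $Y$, and it is $(D,\,CTM^4)$-bounded with
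\[
D=C\big(\sqrt{G\log T}+\sqrt{TL/p}+T\big).
\]
By Lemma~\ref{lem:sample}, $Y$ embeds with distortion $3D$ in dimension $CT^2M^8L$. By Lemma~\ref{lem:reduce}, $X$ embeds with distortion $CD$ in dimension $CL^5M^8\le M^9=4^{9p}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
\[
p=\Big\lfloor\min\Big\{\frac{\log k}{9\log4},\ \frac{L^{2/3}}{(\log L)^{1/3}}\Big\}\Big\rfloor,\qquad T=\big\lceil\sqrt{p\log p}\,\big\rceil .
\]
Since $k\ge L^C$ and $n$ is large, we have $p\ge44\log L$, $2\le T\le p/10$ and $T\le L$. So Theorem~\ref{thm:two} applies, and its dimension is at most $k$. The first two terms in its distortion bound are $O(\sqrt L\,(\log p/p)^{1/4})$. Depending on which argument attains the minimum, this is $O(\sqrt L\,(\log\log k/\log k)^{1/4})$ or $O((L\log L)^{1/3})$. The third term is $T=O((L\log L)^{1/3})$.
\end{proof}

\end{document}
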